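\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\Mbar}{\overline M}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\rank}{rank}

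\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\begin{document}

\title{Curves with Maximal Moduli and the Tate Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finitely generated field of characteristic $p$ and let $C/K$ be a curve of genus $g\geq2$ with $3g-3$ moduli. For $p>g$, we prove that the Jacobian of $C$ satisfies Tate's form of the Birch and Swinnerton-Dyer conjecture. This covers every ramified base change of the generic curve, and it yields the Tate conjecture for every surface whose generic fiber is such a curve. In odd characteristic we prove the same for principally polarized abelian varieties whose moduli fill out a subvariety of codimension less than $\lfloor g/2\rfloor$ in an Ekedahl--Oort stratum.
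\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article establishes the Birch and Swinnerton-Dyer conjecture for the generic curve over all of its finitely generated fields of definition. Let $K$ be a finitely generated field of characteristic $p$. A smooth projective curve of genus $g$ over $K$ has \emph{maximal moduli} if it defines the generic point of $M_g\otimes\Fp$. This condition is preserved when $K$ is enlarged, however ramified the extension.

\begin{thm*}[\ref{Theorem:main}]
Let $K$ be finitely generated of transcendence degree $r$ over $\Fp$. Let $J$ be the Jacobian of a curve over $K$ of genus $g\geq2$ with maximal moduli. Assume that $p>g$, or that $p$ is odd and $g\leq4$. Then
\begin{itemize}
\item the $\ell$-primary part of $\Sha(J/K)$ is finite for every prime $\ell\neq p$, and
\item $\rank J(K)=\ord_{s=r}L(J,s)$.
\end{itemize}
\end{thm*}

The $L$-function of an abelian variety $A/K$ is the Euler product of $H^1$ over the closed points of a smooth model of $K$ on which $A$ has good reduction. The theorem is a case of the following conjecture.

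\begin{conjecture}[Tate \cite{Tate}]\label{Conjecture:BSD}
Let $K$ be finitely generated of transcendence degree $r$ over $\Fp$ and let $A/K$ be an abelian variety. Then $\rank A(K)=\ord_{s=r}L(A,s)$.
\end{conjecture}

Ertl, Keller and Qin \cite{EKQ} proved that Conjecture \ref{Conjecture:BSD} is equivalent to the finiteness of the $\ell$-primary part of $\Sha(A/K)$. When $A$ is geometrically isogenous to an abelian variety over a finite field, the conjecture follows from Tate's isogeny theorem; see Milne \cite{Milne} for $r=1$ and Keller \cite{Keller} for bases of higher dimension. We know of no other abelian variety for which the literature proves the conjecture over \emph{every} finite extension of $K$. Our theorem has the following geometric consequence.

\begin{cor*}[\ref{Corollary:Tate}]
Let $S\to T$ be a surjective morphism of smooth, projective, geometrically connected varieties over a finitely generated field. Suppose that the generic fiber is a curve as in Theorem \ref{Theorem:main}. Then the Tate conjecture for divisors holds for $S$ if and only if it holds for $T$. In particular, it holds for $S$ if $S$ is a surface.
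\end{cor*}

\begin{example}
Let $p$ be odd, let $k=\Fp(a,b)$, let $T/k$ be any smooth, projective, geometrically connected curve, and let $f$ be any non-constant function on $T$. Then the Tate conjecture holds for the smooth projective models of the surface
\[
y^2=x(x-1)(x-a)(x-b)(x-f).
\]
These surfaces have unbounded geometric genus. By comparison, the recent results of Hamacher--Yang--Zhao \cite{HYZ} and Guo--Yang \cite{GY} apply over finite fields as well, but require geometric genus one.
\end{example}

We also treat abelian varieties that are not Jacobians. For a principally polarized $A/K$, let $d(A)$ be the dimension of the closure of its moduli point in $A_g\otimes\Fp$, and let $e(A)$ be the dimension of the Ekedahl--Oort stratum containing that point.

\begin{thm*}[\ref{Theorem:AV}]
Let $p$ be odd and let $A/K$ be a principally polarized abelian variety of dimension $g\geq2$. If $e(A)-d(A)<\lfloor g/2\rfloor$, then $A$ satisfies Conjecture \ref{Conjecture:BSD}.
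\end{thm*}

Here is an outline of the proofs. We must show that certain infinitely $\ell$-divisible Brauer classes vanish. They do so over the supersingular locus, by the theorem of Tate, Zarhin and Mori. Our tool for spreading this vanishing is Theorem \ref{Theorem:Lefschetz}: a class that vanishes over the poles of two independent functions on the base vanishes everywhere. For abelian varieties, the two functions are built from the generalized Hasse invariants of Boxer \cite{Boxer} and Goldring--Koskivirta \cite{GK}. This settles genus $2$, and we proceed by induction on the genus. The induction handles the boundary of $\Mbar_g$, except for the elliptic tails; these are handled by moving them into the divisor of irreducible nodal curves. We then pass from the boundary to the interior along a filtration of the kind introduced by Diaz \cite{Diaz} and Looijenga \cite{Looijenga}.

\begin{rem}
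The closest predecessor of Theorem \ref{Theorem:Lefschetz} is the theorem of Morrow \cite[Corollary 1.5]{Morrow}, which extends a line bundle from a smooth ample divisor when its crystalline class extends. Lazda and P\'al \cite{LP} treat semistable degenerations, and Ambrosi \cite{Ambrosi} deduces an $\ell$-adic statement at Galois-generic points. We need $\ell$-adic classes and very special, singular divisors, and so we give a direct proof.

The proof first thickens an ample curve, at the cost of a power of $p$, and then algebraizes by positivity. Algebraization of this sort goes back to Hironaka and Matsumura \cite{HM}, and Krishnamoorthy and P\'al \cite{KP} use the same two steps to extend abelian schemes from an ample curve. We algebraize by auxiliary polynomials, in the tradition described by Bost \cite{Bost}, because we need bounds that are uniform in a tower of covers.
\end{rem}

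\begin{rem}
Conjecture \ref{Conjecture:BSD} remains open in general, and we prove nothing new when $r=1$. The analog of Theorem \ref{Theorem:main} for $g=1$ would be the conjecture for all non-isotrivial elliptic curves. We also do not treat $p=2$, or curves with $g\geq5$ and $p\leq g$. The inequality $p>g$ is used only in Lemma \ref{Lemma:Diaz}.
\end{rem}

The article is arranged as follows.
\begin{itemize}
\item Section \ref{Section:Brauer} translates the problem into one about Brauer classes.
\item Section \ref{Section:Approximate} algebraizes points of small height that are given only near a line in the plane.
\item Section \ref{Section:Lefschetz} proves Theorem \ref{Theorem:Lefschetz}.
\item Section \ref{Section:AV} treats abelian varieties.
\item Section \ref{Section:Curves} treats curves and proves the main theorem.
\end{itemize}

\section{Notation and Conventions}
\begin{itemize}
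\item We fix primes $\ell\neq p$. A \emph{finitely generated field} is finitely generated over $\Fp$.
\item A variety is an integral separated scheme of finite type over a field.
\item For an abelian group $M$, set $T_\ell M=\varprojlim M[\ell^j]$. This group is torsion-free. Its elements are written $\alpha=(\alpha_j)$.
\item For a scheme $Y$, set $B(Y)=T_\ell H^2_{\text{\'et}}(Y,\Gm)$. The value of $\alpha\in B(Y)$ at a point $y$ is $\alpha(y)\in B(\kappa(y))$.
\item For a field $F$, a class $\alpha\in B(F)$ is \emph{unramified} if it lies in $B(\cO_v)$ for every discrete valuation $v$ of $F$. It then has a value $\alpha(v)\in B(\kappa(v))$. These classes form the group $B_{nr}(F)$. Any class pulled back from a proper $\Fp$-scheme is unramified.
\item If $Y$ is regular and integral with function field $F$, then $B_{nr}(F)\subset B(Y)\subset B(F)$, by purity and injectivity for the Brauer group \cite[Chapter 3]{CTS}.
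\item As in \cite{EKQ}, $\Sha(A/K)$ consists of the classes in $H^1(K,A)$ that die over the strict henselization at every discrete valuation of $K$.
\end{itemize}

\section{Divisible Brauer Classes}\label{Section:Brauer}

\begin{lem}\label{Lemma:vanishing}
\begin{enumerate}
\item If $F'/F$ is an extension of finitely generated fields, then $B(F)\to B(F')$ is injective.
\item Let $Y$ be of finite type over a finitely generated field and let $\alpha\in B(Y)$. The set of points at which $\alpha$ vanishes is compatible with pullback and stable under specialization.
\end{enumerate}
\end{lem}
\begin{proof}
Write $F'$ as the function field of a regular $F$-variety. A class of $\Br(F)$ that dies in $F'$ dies on this variety, and so it is killed by the degree of any closed point. As $B(F)$ is torsion-free, this proves (1) and the compatibility with pullback. If $y$ specializes to $y'\neq y$, choose a divisorial valuation $v$ of $\kappa(y)$ centered at $y'$. If $\alpha(y)=0$, then $\alpha$ vanishes on $\cO_v$, hence on $\kappa(v)$, hence at $y'$ by (1).
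\end{proof}

Let $V$ be a smooth, projective, geometrically connected variety over a finitely generated field $K$. We call $\alpha\in B(V)$ \emph{constant} if it comes from the ground field after some finitely generated extension of $K$. If $o\in V(K)$, this is equivalent to $\alpha=\alpha(o)$, by Lemma \ref{Lemma:vanishing}.

\begin{defn}
The variety $V$ has \emph{property} (T) if, for every finitely generated extension $K'/K$, every class in $B_{nr}(K'(V))$ is constant.
\end{defn}

\begin{lem}\label{Lemma:value}
If $\alpha\in B_{nr}(K(V))$ and $o\in V(K)$, then $\alpha(o)\in B_{nr}(K)$. Hence, to verify {\rm(T)}, it suffices to show that unramified classes vanishing at a rational point are zero.
\end{lem}
\begin{proof}
Spread $V/K$ out to a morphism of projective $\Fp$-varieties, and let $Y$ be a smooth projective alteration of its source \cite{dJ}. Then $\alpha$ extends to $Y$. Evaluating at a closed point of $Y_K$ above $o$, we see that $\alpha(o)$ is unramified over a finite extension of $K$. Its residues lie in the groups $H^1(\kappa(v),\ZZ_\ell)$, which are torsion-free and inject under finite extensions. So the residues vanish.
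\end{proof}

\begin{lem}\label{Lemma:Zarhin}
Let $A$ be an abelian variety over a finitely generated field $K$. Let $L$ be the function field of a smooth projective curve $T/K$ with a rational point. Then $T_\ell H^1(K,A)\to T_\ell H^1(L,A)$ is surjective.
\end{lem}
\begin{proof}
Lift a class on the right to $\xi\in\varprojlim H^1(L,A[\ell^j])$. The residue of $\xi$ at a closed point of $T$ is a Galois invariant of $T_\ell A(-1)$, and is zero for reasons of weight. Thus the restriction of $\xi$ to $T_{K^{sep}}$ is a Galois-equivariant map $T_\ell\mathrm{Jac}(T)\to T_\ell A$. By the theorem of Tate, Zarhin and Mori \cite[XII.2.5]{MB}, such maps lie in $\Hom(\mathrm{Jac}(T),A)\otimes\ZZ_\ell$. After we subtract the Kummer class of the corresponding element of $A(L)\otimes\ZZ_\ell$, the class $\xi$ is inflated from $K$.
\end{proof}

\begin{cor}\label{Corollary:supersingular}
If $A$ is a supersingular abelian variety over a finitely generated field $K$, then every class in $B(A)$ is constant.
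\end{cor}
\begin{proof}
We may replace $K$ by a finite extension. We may then assume that $A$ is isogenous to an abelian variety over a finite field \cite{Oort74}, and that $\Pic(A_{K^{sep}})$ is the direct sum of $A^t(K^{sep})$ and a trivial Galois lattice. The Picard number of $A$ equals $b_2$, so $B(A_{K^{sep}})=0$. Hence $B(A)=B(K)\oplus T_\ell H^1(K,A^t)$.

The last group injects under finite extensions and isogenies. It vanishes over finite fields by Lang's theorem. It therefore vanishes in general, by Lemma \ref{Lemma:Zarhin} and induction on the transcendence degree.
\end{proof}

\begin{fact}[Ertl--Keller--Qin \cite{EKQ}]\label{Fact:EKQ}
Let $V/K$ be as above and let $A/K$ be an abelian variety.
\begin{enumerate}
\item (Theorem D.) After tensoring with $\QQ$, there is an exact sequence
\[
0\to B_{nr}(K)\to\ker\big(B_{nr}(K(V))\to B(V_{K^{sep}})\big)\to T_\ell\Sha(\Pic^0_{V,red}/K)\to0.
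\]
\item (Theorem A.) Conjecture \ref{Conjecture:BSD} holds for $A$ if and only if the $\ell$-primary part of $\Sha(A/K)$ is finite.
\item (Theorem E and Corollary C.) Let $S\to T$ be a surjective morphism of smooth, projective, geometrically connected varieties over a finitely generated field. Suppose that the generic fiber is a smooth, geometrically connected curve whose Jacobian has $T_\ell\Sha=0$. Then the Tate conjectures for divisors on $S$ and on $T$ are equivalent.
\end{enumerate}
\end{fact}

\begin{cor}\label{Corollary:T_implies_BSD}
If $V$ has {\rm(T)}, then $A=\Pic^0_{V,red}$ satisfies Conjecture \ref{Conjecture:BSD} and the $\ell$-primary part of $\Sha(A/K)$ is finite. A curve has {\rm(T)} if its Jacobian does.
\end{cor}
\begin{proof}
By Fact \ref{Fact:EKQ}(1) and Lemma \ref{Lemma:value}, $T_\ell\Sha$ vanishes over any finite extension over which $V$ has a point. Hence it vanishes over $K$. The group $\Sha(A/K)[\ell]$ is finite: it lies in the image of $H^1(U,A[\ell])$, for a smooth model $U$ of $K$ on which $A$ has good reduction. So the $\ell$-primary part is finite, and Fact \ref{Fact:EKQ}(2) applies. For the last claim, apply Fact \ref{Fact:EKQ}(1) to the Jacobian and then to the curve, over every extension of $K$.
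\end{proof}

\section{Approximate Points}\label{Section:Approximate}

In this section $k$ is an infinite finitely generated field. Let $H\subset\PP^2=\PP^2_k$ be the line $X_0=0$, and set $t=X_0/X_1$ and $u=X_2/X_1$. We fix a finite extension $K$ of $k(t,u)$. We also fix an abelian variety $J\subset\PP^M_K$, with a projectively normal embedding by a symmetric line bundle. The extension $E/K$ below will vary, and \emph{all constants are independent of $E$}.

As in formal patching \cite{HH}, we cover a neighborhood of $H$ by two pieces. Set
\[
R_1=k[u][[t]],\qquad R_2=k[[u^{-1},t/u]],\qquad R_0=k((u^{-1}))[[t]]\supset R_1,R_2 .
\]
The equation of $H$ in $R_i$ is $t_i$, where $t_0=t_1=t$ and $t_2=t/u$. The maps $R_i/t_i^r\to R_0/t^r$ are injective.

Let $E/K$ be finite, let $m=[E:k(t,u)]$, and let $\pi\colon W_E\to\PP^2$ be the normalization in $E$. The sheaf $\cE=\pi_*\cO$ is locally free of rank $m$. The rings $S_i=\cE\otimes R_i$ are normal by excellence. Let $E_i$ be the total ring of fractions of $S_i$; for $E=K$ we write $K_i$. There are two kinds of \emph{places}.
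\begin{itemize}
\item A \emph{horizontal} place $w$ is the normalized valuation at a height one prime of $S_i$ not containing $t_i$, for $i=1$ or $2$. If it lies over $\mathfrak p\subset R_i$, set $\deg w=[\kappa(w):\kappa(\mathfrak p)]\dim_kR_i/(\mathfrak p,t_i)$.
\item A \emph{vertical} place $v$ is the valuation of a factor of $E_0$, scaled so that $v(t)=1$. Its degree is the degree of that factor over $\Frac R_0$. These degrees add up to $m$.
\end{itemize}
Let $x=(x_1,x_2)$ be a pair of vectors of equal length, where $x_i$ has entries in $E_i$ and is non-zero in every factor. We write $w(x)$ for the least valuation of an entry of the relevant $x_i$, using $x_1$ at the vertical places. We call $x$ \emph{matched} if $v(x_1-x_2)>v(x_1)$ for every vertical $v$. A vector over $E$ is regarded as a matched pair. Set
\[
\pol(x)=\frac1m\sum_{w\text{ horizontal}}\deg w\cdot\max(0,-w(x)).
\]

\begin{lem}\label{Lemma:product}
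A matched pair $a$ of scalars satisfies $\sum_w\deg w\cdot w(a)=0$, the sum being over all places. In particular, if $a\in E^\times$ lies in $t^rS_0$, then $r\leq\pol(a)$.
\end{lem}
\begin{proof}
By taking norms, we may assume that $a_i\in\Frac R_i$. The two elements have the same leading term $t^rb(u)$. The horizontal places of $R_1$ contribute $\deg b$. As $t^rb=t_2^r\,u^rb$, those of $R_2$ contribute $-r-\deg b$. The vertical place contributes $r$.
\end{proof}

Hence the \emph{height} $h(x)=-\frac1m\sum_w\deg w\cdot w(x)$ of a matched pair depends only on the two projective points that it represents. It is unchanged by extension of $E$.

\begin{defn}
Let $\cJ$ be the N\'eron model of $J_{K_0}$. For $n\geq1$, set $J(E_0)^{(n)}=\ker(\cJ(S_0)\to\cJ(S_0/t^n))$; this group is uniquely $\ell$-divisible. The group of \emph{approximate points of order $n$} is
\[
J_n(E)=\{(\sigma_1,\sigma_2)\in J(E_1)\times J(E_2)\mid\sigma_1-\sigma_2\in J(E_0)^{(n)}\}.
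\]
It contains $J(E)$.
\end{defn}

\begin{lem}\label{Lemma:height}
There is an integer $c_0$ such that the following hold for all $n>c_0$.
\begin{enumerate}
\item Let $\sigma\in J_n(E)$. For a general linear form $\lambda$ over $k$, the coordinate vectors $x_i$ of $\sigma_i$ with $\lambda(x_i)=1$ have entries in $S_0$ and satisfy $x_1\equiv x_2$ modulo $t^{n-c_0}$. Hence $h(\sigma):=h(x)=\pol(x)$ is defined.
\item There is a quadratic form $\hat h$ on $J_n(E)$, compatible with extension of $E$, such that $|h-\hat h|\leq c_0$.
\end{enumerate}
\end{lem}
\begin{proof}
By the theorem of the cube, there is a vector $\Phi$ of forms of bidegree $(2,2)$ over $K$, without common zero on $J\times J$, such that $\Phi(P,Q)$ represents the Segre image of $(P+Q,P-Q)$. By the Nullstellensatz, coordinate vectors $x,y$ of points of $J$ satisfy
\begin{equation}\label{eq:Phi}
|w(\Phi(x,y))-2w(x)-2w(y)|\leq\epsilon_w .
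\end{equation}
Here $\epsilon_w=\sum_z\max(0,-w(z))$, with $z$ running over a fixed finite subset of $K^\times$. Thus $\sum_w\deg w\cdot\epsilon_w=O(m)$, and $\epsilon_v=O(1)$ for vertical $v$.

For (1), take $P=\sigma_2$ and $Q=\sigma_1-\sigma_2$. Near the origin, affine coordinates are convergent power series in local parameters of $\cJ$. So the projective points $Q$ and $0$ are congruent modulo $t^{n-O(1)}$. By \eqref{eq:Phi}, so are $\Phi(P,Q)$ and $\Phi(P,0)$. These are the Segre images of $(\sigma_1,P-Q)$ and $(\sigma_2,\sigma_2)$, so $\sigma_1$ and $\sigma_2$ are congruent to the same order. Now choose $\lambda$ to be non-zero on their reductions at the vertical places.

For (2), let $x,y$ represent $\sigma,\sigma'\in J_n(E)$ as in (1). The pair $\Phi(x,y)$ is matched if $n$ is large, and \eqref{eq:Phi} gives
\[
h(\sigma+\sigma')+h(\sigma-\sigma')=2h(\sigma)+2h(\sigma')+O(1).
\]
Tate's limit $\hat h(\sigma)=\lim4^{-i}h(2^i\sigma)$ has the required properties.
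\end{proof}

Fix a dense open $U\subset W_K$. We call $E/K$ \emph{admissible} if it is Galois of $\ell$-power degree and unramified over $U$. Set $\Gamma_c=H^0(\PP^2,\cE(c))$. Dividing by $X_1^c$, we view $\Gamma_c$ as a subspace of $E$ contained in $S_1\cap u^cS_2$. A non-zero vector $x$ with entries in $\Gamma_c$ has $\pol(x)\leq c$.

\begin{lem}\label{Lemma:sections}
For all $E$ and all $c\in\ZZ$, we have $h^0(H,\cE(c)|_H)\leq m\max(c+1,0)$. There is a constant $c_1$ such that $\dim_k\Gamma_c\geq m(c-c_1)^2/2$ for admissible $E$ and $c\geq c_1$.
\end{lem}
\begin{proof}
Write $W=W_E$. We use a standard Frobenius argument; compare \cite{Keeler}. The absolute Frobenius $F$ of $W$ is finite. For $a\gg0$, Serre vanishing shows that $(\pi_*F^a_*\omega_W)(3)$ is $0$-regular, hence globally generated. The trace $F^a_*\omega_W\to\omega_W$ is surjective at the regular points of $W$. Therefore $\cE^\vee=(\pi_*\omega_W)(3)$ is globally generated outside a finite set. It follows that $\cE|_H$ is a sum of line bundles of degree at most $0$, which proves the first claim.

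Let $\Delta$ be the reduced divisorial part of $W_K\setminus U$, and choose an injection $\omega_{W_K}(\Delta)\to\cO_{W_K}(c_1-3)$. If $E/K$ is admissible, then it is tame, and we get an injection $\omega_W\to\cO_W(c_1-3)$. So $\cE^\vee$ injects into $\cE(c_1)$. Hence $\cE(c_1)$ contains $\cO^{\oplus m}$, and the second claim follows.
\end{proof}

\begin{prop}\label{Proposition:algebraize}
There is an integer $n>c_0$ with the following property. Let $E/K$ be admissible, and let $\gamma\mapsto\tau_\gamma$ be a cocycle on $\Gal(E/K)$ whose values are torsion points of $J(E)$. Suppose that some $\sigma\in J_n(E)$ satisfies $\hat h(\sigma)\leq1$ and $\gamma\sigma=\sigma+\tau_\gamma$ for all $\gamma$. Then $\tau$ has trivial class in $H^1(K,J)$.
\end{prop}
\begin{proof}
The graph of addition in $J^3$ is cut out of $(\PP^M_K)^3$ by finitely many multihomogeneous forms $\Psi$. We may assume that they have degree at most $\delta$ in each factor and coefficients in $K\cap\Gamma_{c_2}$, for constants $\delta$ and $c_2$. For an integer $c\geq c_1$, set
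\[
n'=c_2+2\delta(M+1)c+\delta c_0+1,\qquad n=n'+c_0 .
\]
As $n'$ is linear in $c$, we can fix $c$ so large that
\begin{equation}\label{eq:count}
(c-c_1)^2>\binom{c+2}{2}+(1+c_0)n' .
\end{equation}
Let $\sigma$ be as in the statement, and choose $\lambda,x_1,x_2$ as in Lemma \ref{Lemma:height}.

\emph{Step 1.} Let $\phi=(\phi_1,\phi_2)$ be one coordinate of $x$. We claim that there are $a,b\in\Gamma_c$, with $a\neq0$, such that $a\phi_1\equiv b$ modulo $t^{n'}S_0$.

For $i=1,2$, let $\Lambda_i\subset E_i$ be the reflexive hull of $S_i+S_i\phi_i$. It is locally free over the two-dimensional regular ring $R_i$, and $\Lambda_i\otimes R_0=S_0$. Hence $\Lambda_i/t_i^r$ injects into $S_0/t^r$. We use bars for reduction modulo $t_i$. By taking the determinant of $S_i\to\Lambda_i$, we find
\[
\dim_k\bar\Lambda_1/\bar S_1+\dim_k\bar\Lambda_2/\bar S_2=\sum_{w\text{ horizontal}}\deg w\cdot\max(0,-w(\phi))\leq mh(\sigma)\leq m(1+c_0).
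\]
Let $I_r\subset S_0/t^r$ be the intersection of the images of $\Lambda_1$ and $u^c\Lambda_2$. Division by $t^r$ embeds the kernel of $I_{r+1}\to I_r$ in $\bar\Lambda_1\cap u^{c-r}\bar\Lambda_2$. This space contains
\[
\bar S_1\cap u^{c-r}\bar S_2=H^0(H,\cE(c-r)|_H)
\]
with codimension at most $m(1+c_0)$. Summing over $r<n'$ and using Lemma \ref{Lemma:sections}, we get
\[
\dim_kI_{n'}\leq m\binom{c+2}{2}+m(1+c_0)n'.
\]
As $\phi_1\equiv\phi_2$ modulo $t^{n'}$, the rule $(a,b)\mapsto a\phi_1-b$ defines a linear map $\Gamma_c^{\oplus2}\to I_{n'}$. It has a non-zero kernel by \eqref{eq:count} and Lemma \ref{Lemma:sections}. If $(0,b)$ is in the kernel, then $b=0$ by Lemma \ref{Lemma:product}. This proves the claim.

\emph{Step 2.} Apply Step 1 to all $M+1$ coordinates and clear denominators. We obtain a non-zero $a\in\Gamma_{(M+1)c}$ and a vector $z$ over $\Gamma_{(M+1)c}$ with $z\equiv ax_1$ modulo $t^{n'}$. Then $\lambda(z)\equiv a$, so $z\neq0$ by Lemma \ref{Lemma:product}.

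Let $y\in E^{M+1}$ represent $\tau_\gamma$ as in Lemma \ref{Lemma:height}. As $\hat h(\tau_\gamma)=0$, we have $\pol(y)\leq c_0$. Since $\Psi(x_1,y,\gamma x_1)=0$, the element $\Psi(z,y,\gamma z)$ of $E$ lies in $t^{n'}S_0$. If it were non-zero, then $\pol$ would take a value less than $n'$ on it, contradicting Lemma \ref{Lemma:product}. So every $\Psi$ vanishes at $(z,y,\gamma z)$. In other words, $z$ defines a point $P\in J(E)$ with $\gamma P=P+\tau_\gamma$ for all $\gamma$.
\end{proof}

\section{A Lefschetz Theorem}\label{Section:Lefschetz}

We begin with two lemmas, in the notation of Section \ref{Section:Approximate}.

\begin{lem}\label{Lemma:lifting}
Let $\cC\to\PP^2$ be a surjective morphism from a projective $k$-variety of dimension $3$. Let $D$ be the reduced preimage of $H$, and let $\cL\in\Pic(D)$. For $i=1,2$, there is a power $q$ of $p$ such that $\cL^q|_{D_{R_i}}$ extends to a line bundle on $\cC_{R_i}$.
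\end{lem}
\begin{proof}
Write $\cO$ for the structure sheaf of $\cC_{R_i}$ and $t$ for $t_i$. The fibers of $\cC\to\PP^2$ are curves, except for finitely many surfaces. So $H^3(\cO)=0$, and $H^2(\cO)$ is killed by some $t^b$. It follows that multiplication by $t^b$ gives the zero map $H^2(\cO/t)\to H^2(\cO/t^{b+1})$.

Suppose that we have a line bundle modulo $t^r$, with $r>2b$. The obstruction to lifting it modulo $t^{r+1}$ lies in $H^2(t^r\cO/t^{r+1}\cO)$. Its image in $H^2(t^{r-b}\cO/t^{r+1}\cO)$ is zero. Therefore the reduction of our line bundle modulo $t^{r-b}$ lifts modulo $t^{r+1}$.

Some $\cL^q$ lifts modulo $t^{2b+1}$, since a power of Frobenius on this thickening factors through $D_{R_i}$. Iterating the previous paragraph gives a formal line bundle, which is algebraic by Grothendieck's existence theorem.
\end{proof}

\begin{lem}\label{Lemma:torsion}
The group $J(K_0)[\ell^\infty]$ is finite.
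\end{lem}
\begin{proof}
Consider the following property of a field: semi-abelian varieties over its finite extensions have finitely many rational points of $\ell$-power order. It holds for $k$. It passes from the residue field to a complete discretely valued field. For tori this is clear. For abelian varieties, the $\ell$-primary torsion injects into the special fiber of the N\'eron model, which after a finite extension is built from finite, unipotent and semi-abelian groups. So the property holds for $k((u^{-1}))((t))$.
\end{proof}

\begin{thm}\label{Theorem:Lefschetz}
Let $k\subset K$ be finitely generated fields, and let $f_1,f_2\in K$ be algebraically independent over $k$. Let $V/K$ be a smooth, projective, geometrically connected variety, and let $\alpha\in B_{nr}(K(V))$. Suppose that
\begin{itemize}
\item $\alpha$ vanishes at some point of $V(K)$, and
\item $\alpha(v)=0$ for every divisorial valuation $v$ of $K(V)$ that is trivial on $k$ and has $\min(v(f_1),v(f_2))<0$.
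\end{itemize}
Then $\alpha=0$.
\end{thm}
\begin{proof}
\emph{Step 1: a normal crossings model.} We may assume that $\dim V>0$. Let $T$ be a projective model of $k$ over $\Fp$. By \cite[Theorem 4.1]{dJ}, there is a smooth projective $\Fp$-variety $Y$, with function field finite over $K(V)$, such that the rational maps $Y\to T$ and $(1:f_1:f_2)\colon Y\to\PP^2_{\Fp}$ are morphisms and the preimage of $X_0=0$ has strict normal crossings. The class $\alpha$ extends to $Y$.

Let $Z$ be the reduced union of those components of this preimage that dominate $T$. By hypothesis, $\alpha$ vanishes on each component of $Z$. Consider the Mayer--Vietoris spectral sequence for $\Gm$ on $Z$. The strata are smooth and projective over $\Fp$, so their unit groups and Picard groups are finitely generated. Hence $\Pic(Z)$ is finitely generated, and so is the kernel of restriction from $H^2(Z,\Gm)$ to the components. A finitely generated group has $T_\ell=0$. Therefore $\alpha|_Z=0$.

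\emph{Step 2: reduction to a curve.} Over an algebraic closure of $K(V)$, choose an irreducible curve in $V$ through the given rational point and the tautological point. A finite cover of its normalization maps to $Y$. After enlarging $K$, we obtain a smooth, projective, geometrically connected curve $C/K$ with a dominant map to $Y$ over $T\times\PP^2_{\Fp}$, and a point $o\in C(K)$ at which $\alpha$ vanishes. By Lemma \ref{Lemma:vanishing}, it suffices to show that $\alpha|_C=0$.

Let $J$ be the Jacobian of $C$. Enlarge $K$ further, and adjoin to $k$ a transcendence basis of $K/k(f_1,f_2)$. We may thus assume that $J[\ell]$ is split, that $k$ is infinite, and that $K$ is finite over $k(f_1,f_2)$. We are now in the setting of Section \ref{Section:Approximate}. Choose a projective model $\cC\to\PP^2_k$ of $C$ that maps to $Y$. The reduced preimage $D\subset\cC$ of $H$ maps into $Z$. Choose $U\subset W_K$ over which $(C,o)$ extends to a smooth proper pointed curve mapping to $Y$. Let $n$ be given by Proposition \ref{Proposition:algebraize}.

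\emph{Step 3: approximate points from line bundles.} Let $\cL\in\Pic(Z)$. By Lemma \ref{Lemma:lifting}, the pullback of some $\cL^q$ to $D$ extends to line bundles $\cL_i$ on $\cC_{R_i}$, for $i=1,2$. Restrict them to $C_{K_i}$ and subtract multiples of $o$, to get points $s_i\in J(K_i)$.

The bundle $\cL_1\otimes\cL_2^{-1}$ on $\cC_{R_0}$ is trivial on the reduced special fiber. Over a finite extension of each factor of $K_0$, pull it back to a semistable model of $C$ dominating $\cC_{R_0}$. We see that $s_1-s_2$ lies in the formal group of $\Pic^0$ of this model. So $p^r(s_1-s_2)$ tends to $0$ in $J(K_0)$, and lies in the open subgroup $J(K_0)^{(n)}$ for large $r$. After increasing $q$, we have $(s_1,s_2)\in J_n(K)$.

Apply this, with a common $q$, to generators $\cL^{(1)},\dots,\cL^{(\rho)}$ of $\Pic(Z)$. We obtain $s^{(1)},\dots,s^{(\rho)}\in J_n(K)$. Let $\mu$ be the order of $J(K_0)[\ell^\infty]$, which is finite by Lemma \ref{Lemma:torsion}. As $\hat h$ is a quadratic form, there is an integer $Q\geq2$ such that
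\begin{equation}\label{eq:Q}
\hat h\Big(\mu\sum_ar_as^{(a)}\Big)\leq Q^2\max_ar_a^2\qquad\text{for all }r_1,\dots,r_\rho\in\ZZ .
\end{equation}

\emph{Step 4: division by $\ell^j$.} Fix $j$, and lift $\alpha_j$ to $\xi\in H^2(Y,\mu_{\ell^j})$. Restrict $\xi$ to $C$, and subtract the multiple of the class of $o$ that makes it geometrically trivial. The Hochschild--Serre spectral sequence then gives a class $\eta\in H^1(K,J[\ell^j])$, which is unramified over $U$. This construction commutes with extension of the ground field, and with the right choice of sign it takes Chern classes to Kummer classes. As $\alpha(o)=0$, the image of $\eta$ in $H^1(K,J)$ has the same order as $\alpha_j|_C$.

Since $\alpha_j|_Z=0$, we can write $\xi|_Z=\sum_am_ac_1(\cL^{(a)})$ with $m_a\in\ZZ$. By Dirichlet's approximation theorem, there are integers $b$ and $r_a$ with
\[
1\leq b\leq Q^\rho,\qquad r_a\equiv bm_a\pmod{\ell^j},\qquad|r_a|\leq\ell^j/Q .
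\]
Set $s=\sum_ar_as^{(a)}\in J_n(K)$. By proper base change for henselian pairs \cite{Gabber}, the equality $bq\xi=\sum_ar_ac_1(\cL^{(a)}_i)$ holds on $\cC_{R_i}$, because it holds on $D_{R_i}$. Thus the restriction of $bq\eta$ to $K_i$ is the Kummer class of $s_i$, for $i=1,2$.

Let $E/K$ be the smallest Galois extension that splits $J[\ell^j]$ and kills $\eta$. It is admissible, because $J[\ell]$ is split. Represent $bq\eta$ by a cocycle $\tau$ on $\Gal(E/K)$. By the previous paragraph, there are $\sigma_i\in J(E_i)$ with
\[
\ell^j\sigma_i=s_i,\qquad\gamma\sigma_i=\sigma_i+\tau_\gamma .
\]
Choose $\epsilon\in J(K_0)^{(n)}$ with $\ell^j\epsilon=s_1-s_2$. Then $\sigma_1-\sigma_2-\epsilon$ is a Galois-invariant $\ell^j$-torsion point, so it is killed by $\mu$. Therefore $\sigma=(\mu\sigma_1,\mu\sigma_2)$ lies in $J_n(E)$. By \eqref{eq:Q},
\[
\hat h(\sigma)=\ell^{-2j}\,\hat h(\mu s)\leq1 .
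\]
Proposition \ref{Proposition:algebraize} shows that $\mu bq\eta$ dies in $H^1(K,J)$.

Thus $\alpha_j|_C$ has order at most $\mu qQ^\rho$, and this bound is independent of $j$. As $B(C)$ is torsion-free, $\alpha|_C=0$.
\end{proof}

\section{Abelian Varieties with Many Moduli}\label{Section:AV}

In this section $p$ is odd and $g\geq2$. Let $\cA$ be the moduli space over $\Fp$ of principally polarized abelian varieties of dimension $g$ with full level $4$ structure. Let $\cA^*$ be its minimal compactification, on which the Hodge line bundle $\omega$ is ample.

The Ekedahl--Oort strata $S_\varphi\subset\cA$ are indexed by the integer sequences $0=\varphi(0),\varphi(1),\dots,\varphi(g)$ with steps $0$ or $1$, and $\dim S_\varphi=\sum_i\varphi(i)$ \cite{Oort01}. We need two facts about them.

\begin{fact}\label{Fact:EO}
\begin{enumerate}
\item \cite[proof of Theorem 4.8]{CO} If $\varphi(\lceil g/2\rceil)=0$, then $S_\varphi$ lies in the supersingular locus.
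\item \cite{Boxer,GK} The stratification extends to a stratification $\cA^*=\bigsqcup S^*_\varphi$, with $S_\varphi$ dense in $S^*_\varphi$. The closure of $S^*_\varphi$ is a union of strata. It carries a section of a positive power of $\omega$ whose non-vanishing locus is $S^*_\varphi$.
\end{enumerate}
\end{fact}

\begin{thm}\label{Theorem:AV}
Let $A$ be a principally polarized abelian variety of dimension $g\geq2$ over a finitely generated field $K$ of odd characteristic. Suppose that $e(A)-d(A)<\lfloor g/2\rfloor$. Then $A$ has property {\rm(T)} and satisfies Conjecture \ref{Conjecture:BSD}.
\end{thm}
\begin{proof}
By Corollary \ref{Corollary:T_implies_BSD}, it suffices to prove (T). The numbers $d=d(A)$ and $e=e(A)$ do not change when we enlarge $K$. So we may assume that $A$ defines a point of $\cA(K)$, and we must show that a class $\alpha\in B_{nr}(K(A))$ with $\alpha(0)=0$ is zero. By Corollary \ref{Corollary:supersingular}, we may assume that $A$ is not supersingular.

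Let $Y_i\subset\cA^*$ be the union of the strata of dimension at most $i$. Consider the sections of Fact \ref{Fact:EO}(2) on the $i$-dimensional closed strata. Raise them to high powers of a common weight, extend them by zero to $Y_i$, add them, and lift the sum to $\cA^*$. We obtain sections $\theta_i$ of one very ample power of $\omega$ such that the zero set of $\theta_i$ on $Y_i$ is $Y_{i-1}$.

If $\varphi(\lceil g/2\rceil)\geq1$, then $\dim S_\varphi\geq\lfloor g/2\rfloor+1$. The supersingular locus is proper, hence closed in $\cA^*$. As $e-d+1\leq\lfloor g/2\rfloor$, Fact \ref{Fact:EO}(1) shows that $Y_{e-d+1}$ lies in the supersingular locus of $\cA$. In particular $d\geq2$, and one of the $d-1$ sections $\theta_e,\dots,\theta_{e-d+2}$ does not vanish at $A$. Call it $\theta$.

Let $k\subset K$ be generated by the ratios of these $d-1$ sections to $\theta$. It has transcendence degree at most $d-2$. So there are sections $\theta',\theta''$ of the same line bundle such that $f_1=\theta'/\theta$ and $f_2=\theta''/\theta$ are algebraically independent over $k$.

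Let $v$ be a valuation as in Theorem \ref{Theorem:Lefschetz}, and let $w$ be its restriction to $K$. Then $\theta$ vanishes at the center of $w$ on $Y_e$. As $w$ is trivial on $k$, so do $\theta_e,\dots,\theta_{e-d+2}$. The center therefore lies in $Y_{e-d+1}$. Hence $A$ extends to an abelian scheme over $\cO_w$ with supersingular special fiber. The class $\alpha$ extends to this regular scheme and vanishes on the zero section. By Corollary \ref{Corollary:supersingular}, it vanishes on the special fiber, which contains the center of $v$. So $\alpha(v)=0$, and Theorem \ref{Theorem:Lefschetz} gives $\alpha=0$.
\end{proof}

\begin{cor}\label{Corollary:low_genus}
In odd characteristic, a curve of genus $2$, $3$ or $4$ with maximal moduli has property {\rm(T)}.
\end{cor}
\begin{proof}
Its Jacobian has $d=3g-3$ and $e\leq g(g+1)/2$. So $e-d$ is at most $0$, $0$ and $1$ respectively. Apply Theorem \ref{Theorem:AV} and Corollary \ref{Corollary:T_implies_BSD}.
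\end{proof}

\section{Curves with Maximal Moduli}\label{Section:Curves}

In this section $g\geq2$, and $\Mbar_g$ is the coarse moduli space over $\Fp$.

\begin{defn}
A \emph{Brauer family} consists of
\begin{itemize}
\item a projective $\Fp$-variety $X$,
\item a flat projective family $\cC\to X$ of geometrically connected nodal curves of arithmetic genus $g$, and
\item a class $\alpha\in B(\cC)$ that vanishes at some point of every fiber.
\end{itemize}
Its \emph{null locus} $N\subset X$ is the set of $x$ such that $\alpha$ vanishes at every point of $\cC_x$.
\end{defn}

Stabilization gives a map $X\to\Mbar_g$. By Lemma \ref{Lemma:vanishing} and flatness, $N$ is compatible with base change and stable under specialization. By a \emph{component} of $\cC_x$ we mean the normalization of an irreducible component of the geometric fiber. The fibers are connected, so $x\in N$ as soon as $\alpha$ is constant on every component of $\cC_x$. This is automatic on rational components. It also holds on components with property (T), because $\cC$ is proper over $\Fp$.

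\begin{lem}\label{Lemma:constant_component}
Consider a Brauer family and a morphism of $\Fp$-varieties $X\to X'$. Let $x\in X$ have image $x'\in X'$, and suppose that $x$ specializes to a point $z\in N$ that also lies over $x'$. Then $\alpha$ is constant on every component of $\cC_x$ that can be defined over the algebraic closure of $\kappa(x')$.

In particular, a connected closed subset of a fiber of $X\to\Mbar_g$ that meets $N$ is contained in $N$.
\end{lem}
\begin{proof}
We may assume that $x\neq z$. Write the component as $C_L$, where $L$ is finite over $\kappa(x)$ and $C$ is defined over a subfield that is finite over $\kappa(x')$. Choose a divisorial valuation $w$ of $L$ centered at $z$. It is trivial on that subfield, and on a larger subfield $K$ over which $L$ has transcendence degree one. After finite extensions of $K$ and $L$, the field $L$ is the function field of a smooth projective curve over $K$, and $w$ is a rational point of this curve. We may also assume that $C(K)\neq\emptyset$.

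We have $B(C_L)=B(L)\oplus T_\ell H^1(L,\mathrm{Jac}(C))$. By Lemma \ref{Lemma:Zarhin}, $\alpha|_{C_L}=\alpha'+\alpha''$ with $\alpha'\in B(C_K)$ and $\alpha''\in B(L)$. The divisor $C\times w$ has its center in $\cC_z$, so $\alpha$ is unramified along it, with value zero. As $C$ is geometrically connected, $\alpha''$ is then unramified at $w$, and $\alpha'=-\alpha''(w)$ is constant. So $\alpha|_{C_L}$ is constant.

For the second claim, take $X'=\Mbar_g$. All components of $\cC_x$ can then be defined over the algebraic closure of $\kappa(x')$. So an irreducible closed subset of a fiber that meets $N$ has its generic point in $N$, and lies in $N$.
\end{proof}

Assume from now on that $p>g$. Let $C$ be a smooth projective curve of genus $g$ over an algebraically closed field. Let $\nu(C)$ be the least number of distinct zeros of a non-constant function on $C$ that has degree at most $g$ and only one pole. The next lemma is a form of the degeneration argument of Diaz and Looijenga \cite{Diaz,Looijenga}.

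\begin{lem}\label{Lemma:Diaz}
\begin{enumerate}
\item We have $1\leq\nu(C)\leq g-1$.
\item Let $C$ be a smooth proper curve of genus $g$ over a discrete valuation ring $R$ of characteristic $p$. Let $P,P_1,\dots,P_\nu$ be distinct sections. Let $f$ be a function on the generic fiber with divisor $\sum m_iP_i-\delta P$, where $m_i>0$ and $1\leq\delta\leq g$. If two of the sections meet, then the geometric special fiber $\bar C$ has $\nu(\bar C)\leq\nu-1$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that a function $h$ has a single pole, of order $\delta'\leq g$. As $\delta'<p$, the form $dh$ has a pole of order $\delta'+1$, and so it has a zero. Subtracting the value of $h$ at this zero gives
\begin{equation}\label{eq:nu}
\nu(C)\leq\delta'-1 .
\end{equation}
Such a function exists. Indeed, the map from $H^0(\omega_C)\otimes\cO_C$ to the bundle of $(g-1)$-jets of $\omega_C$ degenerates at some point $P$, for reasons of degree, and then $h^0(gP)\geq2$. This proves (1).

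For (2), scale $f$ so that its reduction $\bar f$ is non-zero. If $\bar f$ is not constant, then it has one pole and at most $\nu-1$ zeros. Otherwise, all the $P_i$ meet $P$. In that case write $f=a+bh$, with $a,b\in R$ and with $h$ primitive in $H^0(C,\cO(\delta P))/R$. Then $\bar h$ is non-constant and has a single pole, of order $\delta'\leq\delta$. The form $dh/f=b^{-1}df/f$ is a section of $\omega_{C/R}(P+\sum P_i)$. Its reduction has a pole of order $\delta'+1$, so $\delta'\leq\nu$. Now apply \eqref{eq:nu} to $\bar h$.
\end{proof}

\begin{prop}\label{Proposition:interior}
Let $p>g$. Consider a Brauer family whose null locus $N$ contains the preimage of the boundary of $\Mbar_g$. If the image of $X\to\Mbar_g$ has dimension $d\geq g$, then $N=X$.
\end{prop}
\begin{proof}
We may assume that the geometric generic fiber has a smooth stable model $C$. Set $\nu=\nu(C)$. We prove the proposition under the hypothesis $d\geq\nu+1$, which is weaker by Lemma \ref{Lemma:Diaz}(1). We use induction on $\nu$.

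We may replace $X$ by its normalization in any finite extension. Let $X\to X^s\to\Mbar_g$ be the Stein factorization, and let $X^\circ\subset X^s$ be the preimage of $M_g$. Choosing the extension large enough, we may assume that the normal variety $X^\circ$ maps to a fine moduli space of curves with level structure. We may also assume that $C$ has a function with divisor $\sum_{i=1}^\nu m_iP_i-\delta P$, with $\delta\leq g$, such that the function and the points are defined over the function field of $X^\circ$.

Let $\Sigma\subset X^\circ$ be the union of the finitely many prime divisors at whose generic point two of $P,P_1,\dots,P_\nu$ meet. Each of these divisors has dimension $d-1$, and by Lemma \ref{Lemma:Diaz}(2) its generic curve has invariant at most $\nu-1$. In particular, $\Sigma$ is empty if $\nu=1$. For each such divisor, the induction hypothesis applies to a closed subvariety of $X$ mapping onto its closure. The fibers of $X\to X^s$ are connected, so Lemma \ref{Lemma:constant_component} shows that the whole preimage of $\Sigma$ lies in $N$.

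There is a smooth open $X^1\subset X^\circ\setminus\Sigma$, with complement of codimension at least $2$, on which our points extend to disjoint sections. Let $\psi$ and $\psi_1$ be the cotangent lines along $P$ and $P_1$. The bundle $\cO(\sum m_iP_i-\delta P)$ is pulled back from $X^1$. Restricting it to $P$ and to $P_1$ gives
\[
\psi^{\delta}\otimes\psi_1^{m_1}\cong\cO_{X^1}.
\]
Both $\psi$ and $\psi_1$ are pulled back from the cotangent line on $\Mbar_{g,1}$, by quasi-finite maps $X^1\to M_{g,1}$. By Keel \cite[Theorem 0.4]{Keel}, the cotangent line is semi-ample, and big on every subvariety that meets $M_{g,1}$. So for suitable $a>0$, the bundle $\psi_1^{am_1}$ has a non-zero section, and the ratios of sections of $\psi^{a\delta}$ generate a field of transcendence degree $d\geq2$. Multiplying such sections, we find algebraically independent regular functions $f_1,f_2$ on $X^1$. By normality, they are regular on $X^\circ\setminus\Sigma$.

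The other components of the generic fiber are rational, so $\alpha$ vanishes at some point of $C$. Apply Theorem \ref{Theorem:Lefschetz} to $V=C$, with $k=\Fp$ and with $K$ a large finite extension of the function field of $X$. A valuation at which $f_1$ or $f_2$ has a pole is centered at a point of $\cC$ lying over $\Sigma$ or over the boundary, and $\alpha$ vanishes at such points. Hence $\alpha|_C=0$. The generic point of $X$ therefore lies in $N$, and $N=X$.
\end{proof}

It remains to carry out the induction on the genus.

\begin{thm}\label{Theorem:main}
Let $K$ be finitely generated of transcendence degree $r$ over $\Fp$. Let $C/K$ be a curve of genus $g\geq2$ with maximal moduli, and let $J$ be its Jacobian. Assume that $p>g$, or that $p$ is odd and $g\leq4$. Then, for every prime $\ell\neq p$, the curve $C$ has property {\rm(T)} and the $\ell$-primary part of $\Sha(J/K)$ is finite. Moreover,
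\[
\rank J(K)=\ord_{s=r}L(J,s).
\]
\end{thm}
\begin{proof}
By Corollary \ref{Corollary:T_implies_BSD}, it suffices to prove (T). By Corollary \ref{Corollary:low_genus} and induction, we may assume that $p>g\geq3$ and that curves with maximal moduli of genus $2,\dots,g-1$ have (T).

Let $\alpha\in B_{nr}(K(C))$ vanish at a rational point. By de Jong \cite[3.6, 4.1, 5.8]{dJ}, after a finite extension of $K$, the curve $C$ is the generic fiber of a semistable curve $\cC\to X$ with $\cC$ and $X$ smooth and projective over $\Fp$. The class $\alpha$ extends to $\cC$. It vanishes at all points in the closure of our rational point, and this closure meets every fiber. So we have a Brauer family, and $X\to\Mbar_g$ is surjective. We must show that $N=X$. As $3g-3\geq g$, Proposition \ref{Proposition:interior} reduces us to showing that $N$ contains the preimage of the boundary.

Let $X\to X^s\to\Mbar_g$ be the Stein factorization. As $\Mbar_g$ is normal, the preimage in $X^s$ of a boundary divisor $\Delta_i$ is a union of prime divisors $D$ that map onto $\Delta_i$. By Lemma \ref{Lemma:constant_component}, it suffices to find, for each $D$, a closed subvariety of $X$ that lies in $N$ and maps onto $D$.

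First suppose that $i=0$ or $2\leq i\leq g/2$. Let $x\in X$ lie over the generic point of $D$. The non-rational components of $\cC_x$ have maximal moduli, and their genera lie between $2$ and $g-1$. They have (T), so the closure of $x$ lies in $N$. In particular, $N$ contains the entire preimage of $\Delta_0$.

Now suppose that $i=1$. The gluing map $\Mbar_{1,1}\times\Mbar_{g-1,1}\to\Delta_1$ is finite and surjective. Choose an irreducible component $Y$ of
\[
X\times_{\Mbar_g}(\Mbar_{1,1}\times\Mbar_{g-1,1})
\]
that maps onto $D$. It also maps onto $\Mbar_{1,1}\times\Mbar_{g-1,1}$. Pull the Brauer family back to $Y$. Its generic fiber has two non-rational components. One has genus $g-1$ and maximal moduli, so $\alpha$ is constant on it. The other is an elliptic curve, defined over the algebraic closure of the generic point $\zeta$ of $\Mbar_{1,1}$.

Choose $z\in Y$ lying over $\zeta$ and over an irreducible nodal curve in $\Mbar_{g-1,1}$. Then $z$ maps into $\Delta_0$, so it lies in the null locus. Lemma \ref{Lemma:constant_component}, applied to $Y\to\Mbar_{1,1}$, shows that $\alpha$ is constant on the elliptic component too. Hence the image of $Y$ in $X$ lies in $N$, which completes the proof.
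\end{proof}

\begin{cor}\label{Corollary:Tate}
Let $S\to T$ be a surjective morphism of smooth, projective, geometrically connected varieties over a finitely generated field. Suppose that the generic fiber is a curve as in Theorem \ref{Theorem:main}. Then the Tate conjecture for divisors holds for $S$ if and only if it holds for $T$. In particular, it holds for $S$ if $S$ is a surface.
\end{cor}
\begin{proof}
Combine Theorem \ref{Theorem:main} with Fact \ref{Fact:EKQ}(3). If $S$ is a surface, then $T$ is a curve, for which the conjecture is trivial.
\end{proof}

\end{document}
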